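\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\scrU}{\mathscr{U}}
\newcommand{\scrH}{\mathscr{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
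\newcommand{\St}{\mathrm{St}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\eps}{\varepsilon}

\title[Harish-Chandra series of classical groups]{Harish-Chandra series of unipotent\\
representations of finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cuspidal support of every simple unipotent module of a finite unitary,
symplectic or orthogonal group at an odd unitary prime $\ell$, with no lower bound on
$\ell$. It is read off from the $\widehat{\fsl}_e$-crystal and the $\fsl_\infty$-crystal
of a sum of level 2 Fock spaces, together with an $\ell$-adic expansion. In particular, we
classify the cuspidal unipotent modules in types B, C and D. The main step is to show that
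the last non-zero Harish-Chandra restriction of a simple weakly cuspidal module is simple.
For symplectic and orthogonal groups over fields of even order, where the decomposition
matrices are not known to be unitriangular, our labelling of the cuspidal modules depends
on a choice.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $G_n$ be a classical group of Witt index $n$ over $\bbF_q$, and let $\kk$ be an
algebraically closed field of odd characteristic $\ell\nmid q$. Each simple $\kk G_n$-module
is a quotient of a module obtained by Harish-Chandra induction from a simple cuspidal module
of a Levi subgroup. This cuspidal pair is unique up to conjugation and is called the
\emph{cuspidal support} of the module. For the unipotent blocks, two questions arise:
\begin{itemize}
\item[(a)] which simple modules are cuspidal?
\item[(b)] what is the cuspidal support of a given simple module?
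\end{itemize}
They were answered by Dipper, James and Du for the general linear groups, see \cite{DD97}.
For classical groups at linear primes, Gruber and Hiss \cite{GrH} gave a reduction to
type A. This paper is about the remaining primes, called \emph{unitary}.

\smallskip

Write $v=q^2$ for unitary groups and $v=q$ otherwise, and let $e$ be the order of $v$
modulo $\ell$. Dudas, Varagnolo and Vasserot \cite{DVV1,DVV2} constructed a categorical
action of $\widehat{\fsl}_e$ on the unipotent modules of unitary groups and, for $q$ odd, of
groups of types B and C. They deduced that the branching graph for the Levi subgroups
$G_{n-1}\times\GL_1(v)$ is the crystal graph of a sum of level 2 Fock spaces, as predicted
for unitary groups in \cite{GHJ}. In types B and C this theorem \cite[thm.~6.22]{DVV2}
assumed the unitriangularity of the decomposition matrices, which has since been proved by
Brunat, Dudas and Taylor \cite{BDT}. The categorical action has been extended to other
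classical groups and to larger categories, see \cite{DN,LSZ,HLS}.

\smallskip

This crystal only accounts for the factors $\GL_1(v)$ of a cuspidal support. The groups
$\GL_{e\ell^j}(v)$ also have cuspidal unipotent modules $\St_{e\ell^j}$, and less is known
about their contribution. For unitary groups, question (a) was settled in
\cite[thm.~5.10]{DVV2}. Norton \cite{No} then settled question (b) for $\GU_N(q)$ with
$e\geqslant3$ and $\ell>N/e$, in terms of the $\fsl_\infty$-crystal of Shan--Vasserot and
Losev \cite{SV,Lo}. She suggested that a similar rule should hold in types B and C, and
pointed out that the classification of cuspidal modules was missing there.

\smallskip

We answer both questions for all classical types and all odd unitary primes. Assume that
$e\geqslant2$. Each vertex of the crystal has the form
$$\lambda=\tilde f_{i_1}\cdots\tilde f_{i_c}\,\tilde a_\sigma(\lambda^\circ),$$
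where $\lambda^\circ$ labels a finite dimensional simple module of a rational Cherednik
algebra of type B, $\sigma$ is a partition and $\tilde a_\sigma$ is the corresponding operator
of the $\fsl_\infty$-crystal. Theorem \ref{thm:main} says that the simple module $D_\lambda$
has cuspidal support
$$D_{\lambda^\circ}\boxtimes\St_1^{\boxtimes c}\boxtimes\St_e^{\boxtimes m_0}\boxtimes
\St_{e\ell}^{\boxtimes m_1}\boxtimes\St_{e\ell^2}^{\boxtimes m_2}\boxtimes\cdots,$$
where the integers $m_j$ come from the $\ell$-adic expansions of the multiplicities of the
parts of $\sigma$. If $q$ is odd or $G_n$ is unitary, then $D_\lambda$ is the module labelled
by $\lambda$ through the decomposition matrix. In the other cases we prove that a labelling
with this property exists, but we do not prove that it makes the decomposition matrix
unitriangular. The case $e=1$, which occurs only for unitary groups, is covered by
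Proposition \ref{prop:e=1}.

\smallskip

The proof rests on a statement which involves no labelling and holds for every $q$. Let $D$
be a simple weakly cuspidal unipotent module, and let $j$ be maximal such that its
Harish-Chandra restriction to $G_{n-j}\times\GL_j(v)$ is non-zero. Then this restriction is
\emph{simple} and determines $D$, see Theorem \ref{thm:top}. Moreover, the branching
multiplicities between weakly cuspidal modules are equal to branching multiplicities for
general linear groups, see Theorem \ref{thm:branching}.

\smallskip

Several ideas are borrowed. An endomorphism algebra of the form
$(\kk[x]/x^2)\wr\frakS_m$, and the passage to the quotient by its nilpotent generators, are
used for Cherednik algebras over $\bbC$ in \cite[\S5]{SV}. For unitary groups, the parameter
of this algebra is given by a result of Gruber, see \cite[lem.~5.9]{DVV2}. Matching labels by
triangularity is the method of \cite{DVV1,DVV2,No}. The new point, which removes any bound on
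$\ell$, is that the double centralizer theorem of Brundan, Dipper and Kleshchev \cite{BDK}
controls this quotient, see Lemma \ref{lem:N}.

\smallskip

Section \ref{sec:fock} contains what we need on Fock spaces and Cherednik algebras, and
Section \ref{sec:unip} does the same for finite groups. In Section \ref{sec:hecke} we compute
two families of ramified Hecke algebras. Weakly cuspidal modules are studied in Section
\ref{sec:top}, and the Harish-Chandra series are determined in Section \ref{sec:series}.

\section{Fock spaces and their crystals}\label{sec:fock}

In this section we fix an integer $e\geqslant2$ and a number $h\in e/2+\bbZ$, and we put
$s=(s_1,s_2)=(h-e/2,0)$. All Grothendieck groups are complexified.

\subsection{The Fock space}
The content of the node $A=(x,y,p)$, lying in row $x$ and column $y$ of the component $\mu^p$
of a bipartition $\mu$, is $\ct(A)=y-x+s_p$. The Fock space $\bfF(s)$ has a basis
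$\{|\mu\rangle\}$ indexed by bipartitions, on which the Chevalley generators $e_i$, $f_i$
remove and add nodes of content $i$ modulo $e$. We write $A\leqslant A'$ if
$\ct(A)\equiv\ct(A')$ modulo $e$ and either $\ct(A)<\ct(A')$, or $\ct(A)=\ct(A')$ and
$p\geqslant p'$. The signature rule for this order defines the crystal $B(s)$ of
\cite[\S2.3]{DVV2}. A \emph{source} is a vertex killed by all the operators $\tilde e_i$.

Let $W_m$ be the Weyl group of type $B_m$. We identify $|\mu\rangle$ with the irreducible
character of $W_{|\mu|}$ labelled by $\mu$, and the space $\Lambda_j$ of symmetric functions of
degree $j$ with the class functions on $\frakS_j$. Restriction from $W_m$ to
$W_{m-j}\times\frakS_j$ gives a map $\delta_j:\bfF(s)\to\bfF(s)\otimes\Lambda_j$. By the
Murnaghan--Nakayama rule,
\begin{equation}\label{eq:MN}
\delta_j(x)=\sum_{\nu\vdash j}z_\nu^{-1}\;p_{\nu_1}^\perp p_{\nu_2}^\perp\cdots(x)\otimes p_\nu,
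\end{equation}
where the $p_\nu$ are the power sums and the commuting operators $p_k^\perp$ remove, with the
usual sign, a rim hook of length $k$ from either component.

For $N$ large, arrange the numbers $\mu^1_i+h+1-i$ and $\mu_i^2+1-i$, $1\leqslant i\leqslant N$,
in a sequence $b_1(\mu)\geqslant b_2(\mu)\geqslant\cdots$, and set
$$a_h(\mu)=\sum_i(i-1)\big(b_i(\mu)-b_i(\emptyset)\big).$$

\subsection{Rational Cherednik algebras}\label{ssec:cherednik}
Consider the categories $\calO$ of the rational Cherednik algebras of the groups $W_m$ and
$\frakS_j$ with parameters $\kappa=1/e$ and $s$, in the notation of \cite{Lo}. We denote the
standard and simple modules by $\Delta(\cdot)$ and $L(\cdot)$. Given a partition $\sigma$, let
$\sigma^{[e]}$ be the partition obtained by repeating each part $e$ times. We use the following
results. Those stated in the references for $\kappa<0$ are translated by transposing partitions.
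\begin{itemize}[leftmargin=12mm]
\item[(O1)] The classes of the standard modules identify the Grothendieck groups with $\bfF(s)$
and $\Lambda_j$. Parabolic restriction and induction are exact, biadjoint and transitive, and
they induce the restriction and induction of characters. The module $L(\mu)$ is finite
dimensional if and only if all its proper restrictions vanish \cite{BE,Sh}. We then say that
$\mu$ is \emph{cuspidal}.
\item[(O2)] The classes $[L(\mu)]$ form a perfect basis of $\bfF(s)$ with crystal $B(s)$
\cite{Sh,Lo13}.
\item[(O3)] If $L(\nu)$ is a composition factor of $\Delta(\mu)$, there is a bijection
$A\mapsto A'$ from the nodes of $\mu$ to those of $\nu$ with $A\leqslant A'$, see
\cite{DG,Lo13}. For $\frakS_j$ this implies that $\nu$ dominates $\mu$.
\item[(O4)] The simple modules for $\frakS_j$ whose restriction to $\frakS_{j-1}$ vanishes are
the $L(\sigma^{[e]})$ with $e|\sigma|=j$. They generate a semisimple Serre subcategory
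\cite{Wi}.
\item[(O5)] If $\mu$ is cuspidal, all simple quotients of
$\Ind\big(L(\mu)\boxtimes L(\sigma^{[e]})\big)$ are isomorphic to one module
$L(\tilde a_\sigma\mu)$. The map $(\mu,\sigma)\mapsto\tilde a_\sigma\mu$ is a bijection onto the
set of sources of $B(s)$, see \cite[\S5]{SV} and \cite{Lo}.
\end{itemize}
These notions are combinatorial. The sources are the bipartitions whose abacus is totally
$e$-periodic \cite{JL}. The cuspidal ones are those which are also sources of the
$\fsl_\infty$-crystal, and $\tilde a_\sigma$ moves the $j$-th period $\sigma_j$ steps to the
right \cite{Ger,GN}. We use this description only in Example \ref{ex}.

\begin{lemma}\label{lem:order}
We have $[L(\mu)]\in|\mu\rangle+\sum\bbZ\,|\nu\rangle$, where $|\nu|=|\mu|$ and
$a_h(\nu)<a_h(\mu)$.
\end{lemma}

\begin{proof}
Let $\nu\neq\mu$ and $A\mapsto A'$ be as in (O3). Put $c(A)=\ct(A)+e/2$ on the first component
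and $c(A)=\ct(A)$ on the second. Then $c(A)\leqslant c(A')$, with equality only if $A$ and $A'$
lie on the same diagonal of the same component. So one of these inequalities is strict. Adding
a node $A$ replaces a term $c(A)$ of the sequence $(b_i)$ by $c(A)+1$. Hence, for any real $z$,
$$\sum_i(b_i(\mu)-z)_+=\sum_i(b_i(\emptyset)-z)_++\sum_{A\in\mu}\phi(c(A)-z),$$
where $u_+=\max(u,0)$ and $\phi(u)=(u+1)_+-u_+$. The function $\phi$ is non-decreasing and
$\phi(u)<\phi(0)$ for $u<0$. It follows that $(b_i(\nu))$ strictly dominates $(b_i(\mu))$, so
$a_h(\nu)<a_h(\mu)$. It remains to invert the matrix of multiplicities.
\end{proof}

\begin{lemma}\label{lem:topO}
Let $\mu$ be cuspidal and $\sigma\vdash m$. Then $\delta_j[L(\tilde a_\sigma\mu)]=0$ for $j>em$,
and $\delta_{em}[L(\tilde a_\sigma\mu)]$ is a positive multiple of
$[L(\mu)]\otimes[L(\sigma^{[e]})]$.
\end{lemma}

\begin{proof}
Let $Y$ be the induced module in (O5). Since $\delta_j[L(\mu)]=0$ for $j>0$, the Mackey formula
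for Weyl groups gives $\delta_j[Y]=0$ for $j>em$ and
$\delta_{em}[Y]\in[L(\mu)]\otimes\Lambda_{em}$. Restriction is exact, so the quotient
$L(\tilde a_\sigma\mu)$ has the same two properties. Let $Z$ be its restriction to
$W_{|\mu|}\times\frakS_{em}$. As $\tilde a_\sigma\mu$ is a source, transitivity and (O4) show
that the composition factors of $Z$ have the form $L(\mu)\boxtimes L(\tau^{[e]})$. Simple
objects of a highest weight category have no self-extensions. So $Z$ is semisimple, by (O4) and
the K\"unneth formula. By adjunction and (O5), the partition $\tau$ occurs if and only if
$\tau=\sigma$.
\end{proof}

\section{Unipotent representations}\label{sec:unip}

\subsection{The groups}
Let $q$ be a prime power. We fix one of the towers
$$G_n=\GU_{2n}(q),\ \ \GU_{2n+1}(q),\ \ \Sp_{2n}(q),\ \ \SO_{2n+1}(q),\ \ \Or^+_{2n}(q),\ \
\Or^-_{2n+2}(q).$$
In the fourth case we may assume that $q$ is odd, since otherwise the group is $\Sp_{2n}(q)$.
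Let $G_n^\circ$ be the group of rational points of the identity component. It differs from
$G_n$ only in the last two cases. Put $v=q^2$ for the unitary groups, $v=q$ for the others, and
$GL_j=\GL_j(v)$.

Let $\ell\nmid q$ be an odd prime and $e$ be the order of $v$ modulo $\ell$. \emph{We always
assume that $\ell$ is unitary.} For unitary groups this means that $e$ is odd and
$q^e\equiv-1$, and for the other groups that $e$ is even. In all cases
\begin{equation}\label{eq:unitary}
v^{e/2}\equiv-1\pmod\ell.
\end{equation}
We take $(K,\scrO,\kk)=(\overline{\mathbb Q}_\ell,\overline{\bbZ}_\ell,\overline{\bbF}_\ell)$.
In any argument about finitely many groups, $K$ can be replaced by a large finite extension of
$\mathbb Q_\ell$. An irreducible character of $G_n$ is \emph{unipotent} if it lies over a
unipotent character of $G_n^\circ$. A $\kk G_n$-module is unipotent if it belongs to the sum of
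the blocks containing such characters. Let $\scrU_K$ and $\scrU_\kk$ be the direct sums over
$n$ of the categories of unipotent modules.

\subsection{Harish-Chandra functors}
The parabolic subgroups of $G_n$ are, for us, the stabilizers of flags of totally singular
subspaces. Let $r_j$ be the Harish-Chandra restriction from $G_n$ to $G_{n-j}\times GL_j$. We
write $Y\circ Y'$ for the Harish-Chandra induction of $Y\boxtimes Y'$, both in $G_n$ and in
$GL_n$. These functors are exact, biadjoint and transitive. They preserve unipotent modules
and do not depend on the parabolic subgroup \cite{DD93,HL94}. They satisfy the Mackey formula
\cite{DF}, with double cosets taken in $W_n$. For the even orthogonal groups the proof of this
formula is unchanged, since Witt's theorem gives the same description of the double cosets. In
particular, if $C$ is cuspidal and $Y$ is a $GL_j$-module, then
\begin{equation}\label{eq:vanish}
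r_i(C\circ Y)=0\quad\text{for }i>j.
\end{equation}

\subsection{The decomposition map}
For a unipotent character $\chi$ of $G_n$, let $a(\chi)$ be Lusztig's $a$-value of any
constituent of its restriction to $G_n^\circ$. Let $\bar\chi$ be its reduction modulo $\ell$.

\begin{lemma}\label{lem:dec}\hfill
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] The decomposition map is an isomorphism $[\scrU_K]\to[\scrU_\kk]$.
\item[$\mathrm{(b)}$] Assume that $q$ is odd or that $G_n$ is unitary. There is a unique
bijection $\chi\mapsto D_\chi$ from $\Irr(\scrU_K)$ to $\Irr(\scrU_\kk)$ such that
$\bar\chi\in[D_\chi]+\sum_{a(\psi)<a(\chi)}\bbZ\,[D_\psi]$.
\end{itemize}
\end{lemma}

\begin{proof}
For $G_n^\circ$, part (a) holds over $\bbZ$ by \cite{GH,Ge93}, and part (b) is \cite{Ge91} and
\cite[thm.~A]{BDT}. Assume that $G_n^\circ$ has index 2. Its decomposition matrix $\mathsf D$
on unipotent characters commutes with the action of $G_n/G_n^\circ$. Let $\mathsf D_0$ be the
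submatrix indexed by the fixed characters and the fixed simple modules. Free orbits contribute
even numbers to the entries of $\mathsf D\mathsf D^{-1}$ and $\mathsf D^{-1}\mathsf D$ with
fixed indices, so $\mathsf D_0$ is invertible modulo 2. Now split the Grothendieck groups of
$G_n$ into eigenspaces for the tensor product with the sign character of $G_n/G_n^\circ$. On
the $(+1)$-eigenspaces the decomposition map is the restriction of $\mathsf D$ to the
invariants. On the $(-1)$-eigenspaces its matrix is congruent to $\mathsf D_0$ modulo 2. This
proves (a).

The bijection for $G_n^\circ$ is unique, hence equivariant. If a character $\chi^\circ$ is not
fixed, we match $\Ind\chi^\circ$ with $\Ind D_{\chi^\circ}$. If it is fixed, we match each of
its two extensions with the unique extension of $D_{\chi^\circ}$ occurring in its reduction.
Restricting to $G_n^\circ$ shows that (b) holds.
\end{proof}

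From now on we identify $[\scrU_K]$ with $[\scrU_\kk]$.

\subsection{General linear groups}
We identify the unipotent Grothendieck group of $GL_j$ with $\Lambda_j$, the trivial character
being the Schur function $s_{(j)}$. The simple unipotent $\kk GL_j$-modules $S_\nu$ are labelled
so that $[S_\nu]\in s_\nu+\sum_{\nu'\rhd\nu}\bbZ\,s_{\nu'}$. Put
$$\St_j=S_{(1^j)},\qquad S(\sigma)=S_{\sigma^{[e]}},\qquad
P_m=\St_e\circ\cdots\circ\St_e\quad(m\text{ factors}).$$
Write the multiplicity of the part $i$ in $\sigma$ as $\sum_jn_{ij}\ell^j$ with
$0\leqslant n_{ij}<\ell$, and set
\begin{equation}\label{eq:mj}
m_j(\sigma)=\sum_i i\,n_{ij}.
\end{equation}
The following results can be found in \cite{DD97} and \cite{BDK}.
\begin{itemize}[leftmargin=12mm]
\item[(G1)] The composition factors of $P_m$ are the $S(\sigma)$ with $\sigma\vdash m$. The
cuspidal support of $S(\sigma)$ is $\boxtimes_{j\geqslant0}\,\St_{e\ell^j}^{\boxtimes m_j(\sigma)}$.
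If $e\geqslant 2$, the modules $S(\sigma)$ are the only simple unipotent $\kk GL_j$-modules
whose Harish-Chandra restriction to $GL_{j-1}\times GL_1$ vanishes.
\item[(G2)] Let $\theta\in\bbF_{v^e}^\times$ have order $\ell$, and let $\rho$ be a lattice in
the cuspidal $KGL_e$-module attached to $\theta$. Its reduction is $\St_e$. The endomorphism
algebra of $\rho^{\circ m}$ is the Hecke algebra of $\frakS_m$ with parameter $v^e$, and that of
$P_m$ is its reduction $\kk\frakS_m$.
\item[(G3)] The map $\kk GL_{em}\to\End_{\kk\frakS_m}(P_m)$ is surjective. This is the double
centralizer property of the cuspidal algebra attached to $\theta$, see \cite[\S3.4]{BDK}.
\end{itemize}

\section{The ramified Hecke algebras}\label{sec:hecke}

Endomorphisms of modules act on the right.

\subsection{Intertwining operators}
Let $(a,\tau)$ be either $(1,\scrO)$ or $(e,\rho)$, and let $n=r+am$. Decompose the natural
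module of $G_n$ as the orthogonal sum of that of $G_r$ and of hyperbolic spaces
$H_j=A_j\oplus A_j^*$ with $\dim A_j=a$, $1\leqslant j\leqslant m$. The stabilizer $P$ of the flag
$A_m\subset A_m\oplus A_{m-1}\subset\cdots$ has Levi complement $L=G_r\times GL_a^m$. Let $U$ be
its unipotent radical and $\eps=|U|^{-1}\sum_{u\in U}u$.

For $j\geqslant1$ let $\dot s_j$ exchange $H_j$ and $H_{j+1}$. Let $\dot s_0$ exchange $A_1$ and
$A_1^*$ and fix $H_1^\perp$ pointwise. In $\SO_{2n+1}(q)$ we multiply $\dot s_0$ by its
determinant. With $L$, these elements generate a group
$\widetilde L\simeq G_r\times(\Gamma\wr\frakS_m)$, where $\Gamma=\langle GL_a,\dot s_0\rangle$
contains $GL_a$ with index 2. We have $\widetilde L/L=W_m$.

Conjugation by $\dot s_0$ replaces $\theta$ by $\theta^{-q}$ in unitary groups and by
$\theta^{-1}$ in the others. By \eqref{eq:unitary} this element is conjugate to $\theta$ over
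$\bbF_v$. So $\tau$ is $\dot s_0$-stable and extends to $\Gamma$. We fix an extension, the trivial
one if $\tau=\scrO$. Then $Y\boxtimes\tau^{\boxtimes m}$ is an $\widetilde L$-module for every
$G_r$-module $Y$. For $w\in W_m$ with lift $\dot w\in\widetilde L$, the formula
$$(g\eps\otimes y)B_w=g\eps\dot w\eps\otimes\dot w^{-1}y$$
defines an endomorphism of
$Y\circ\tau^{\circ m}=\scrO G_n\eps\otimes_{\scrO L}(Y\boxtimes\tau^{\boxtimes m})$, which is
natural in $Y$. The next lemma is the usual Howlett--Lehrer theory in this setting.

\begin{lemma}\label{lem:B}\hfill
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] The $B_w$ are invertible. The operator $X_1=B_{s_0}$ and suitable unit
multiples $T_j$ of $B_{s_j}$, $j\geqslant1$, define an action of the affine Hecke algebra of
$\GL_m$ with parameter $v^a$. Its image contains all the $B_w$.
\item[$\mathrm{(b)}$] If $Y$ is a simple cuspidal module over $K$ or $\kk$, the $B_w$ form a basis
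of $\End(Y\circ\tau^{\circ m})$.
\item[$\mathrm{(c)}$] The trace of $B_{s_0}$ on $Y\circ\tau$ is zero.
\end{itemize}
\end{lemma}

\begin{proof}
Invertibility is the theorem of \cite{DD93,HL94}, applied in $G_n^\circ$ to $U$ and
$\dot wU\dot w^{-1}$. If $l(ww')=l(w)+l(w')$, then
$U=(U\cap\dot w^{-1}U\dot w)(U\cap\dot w'U\dot w'^{-1})$. Hence
$\eps\dot w\eps\dot w'\eps=\eps\dot w\dot w'\eps$ and $B_wB_{w'}=B_{ww'}$. This gives the braid
relations of type $B_m$. For $j\geqslant1$ the operator $B_{s_j}$ is induced from the standard
intertwiner of $\tau\circ\tau$. So a unit multiple $T_j$, with a unit independent of $j$,
satisfies $(T_j+1)(T_j-v^a)=0$. These are the defining relations of the affine Hecke algebra.

The operator $B_w$ maps $\eps\otimes(Y\boxtimes\tau^{\boxtimes m})$ injectively into the part of
the induced module supported on $P\dot wP$. These double cosets are distinct. This proves (c)
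and the linear independence in (b). In the situation of (b), the Mackey formula shows that the
endomorphism algebra has dimension $|W_m|$.
\end{proof}

\subsection{The categorical action}\label{ssec:action}
In this subsection $e\geqslant2$ and $\tau=\scrO$. Let $F(Y)=Y\circ\tau$ and let $E$ be the
biadjoint functor. On unipotent modules $E$ coincides with $r_1$. Define $X\in\End(F)$ to be
$v^nB_{s_0}$ on $G_n$-modules, and put $T=vB_{s_1}\in\End(F^2)$. The operator $B_{s_0}$ of the
outer factor of $F^2$ is $B_{s_1s_0s_1}=B_{s_1}B_{s_0}B_{s_1}$. Thus $(E,F,X,T)$ is a
representation datum with parameter $v$ in the sense of \cite[\S1.3]{DVV2}.

By \cite{Lu}, the cuspidal unipotent characters $\xi$ occur in the following groups, where
$t\geqslant0$, and $F(\xi)$ has two constituents whose degrees have ratio $v^{h(\xi)}$:
$$\begin{array}{c|ccc}
\text{group}&\GU_{t(t+1)/2}&\Sp_{2t(t+1)},\ \SO_{2t(t+1)+1}&\Or^{\pm}_{2t^2}\text{ with sign }(-1)^t\\ \hline
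h(\xi)&t+1/2&2t+1&2t
\end{array}$$
Each of these groups has one such character, except for $\Or^\pm_{2t^2}$ with $t\geqslant1$, which
has two. Let $Q_1,Q_2\in\scrO^\times$ be the eigenvalues of $X$ on $F(\xi)$, with $Q_1$ attached
to the constituent of smaller degree (to the trivial one if $h(\xi)=0$). Lemma \ref{lem:B}(c)
gives $Q_1=-v^{h(\xi)}Q_2$. By Lemma \ref{lem:B}(a,b), $\End(F^m\xi)$ is the Hecke algebra of
type $B_m$ with parameters $v$ and $(Q_1,Q_2)$.

The unipotent characters $\chi_\lambda$ are therefore labelled by the pairs $\lambda=(\xi,\mu)$
with $\mu$ a bipartition. We have $F(\chi_{\xi,\mu})=\sum_A\chi_{\xi,\mu\cup A}$, the sum being
over the addable nodes $A=(x,y,p)$, and $X$ acts on the summand indexed by $A$ by the residue
$\res(A)=Q_pv^{y-x}$. This is Lusztig's parametrization: up to a shift, the numbers $b_i(\mu)$
are the entries of the symbol of $\chi_\lambda$ or, for unitary groups, the halves of the
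$\beta$-numbers of its partition. The formulas for the $a$-function then give
\begin{equation}\label{eq:a}
a(\chi_{\xi,\mu})=a(\xi)+\log_q(v)\,a_{h(\xi)}(\mu).
\end{equation}

Put $s_\xi=(h(\xi)-e/2,0)\in\bbZ^2$. We identify $[\scrU_\kk]$ with $\bigoplus_\xi\bfF(s_\xi)$ by
$\chi_{\xi,\mu}\mapsto|\mu\rangle$. Harish-Chandra restriction corresponds to restriction to
parabolic subalgebras of the Hecke algebras. So by Tits' deformation theorem, as in \cite{HL83},
\begin{equation}\label{eq:rdelta}
[r_j]=\delta_j.
\end{equation}
By \eqref{eq:unitary} we have $\res(A)=Q_2v^{\ct(A)}$ in $\kk$. Let $I\subset\kk^\times$ be the
set of all residues. With the arrows $i\to vi$ it is a disjoint union of cycles of length $e$.
Let $\frakg$ be the associated derived Kac--Moody algebra. We let it act on $\bfF(s_\xi)$, and we
colour the arrows of $B(s_\xi)$, through the map $c\mapsto Q_2v^c$ from $\bbZ/e\bbZ$ to $I$. We
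will not need the value of $Q_2$.

Actions of this kind are constructed in \cite{DVV1,DVV2,DN,LSZ,HLS}, following \cite{CR}. We
include a proof which covers all our groups at once. The central elements it uses are the
bubbles of \cite{BSW,LSZ}.

\begin{proposition}\label{prop:action}
The generalized eigenspaces $E_i$, $F_i$ of $X$ define a categorical action of $\frakg$ on
$\scrU_\kk$, and $[\scrU_\kk]=\bigoplus_\xi\bfF(s_\xi)$ as a $\frakg$-module.
\end{proposition}

\begin{proof}
By the above, $[E_i]$ and $[F_i]$ act as $e_i$ and $f_i$. It remains to check that unipotent
characters in the same block have the same weight.

Let $\eps_1$ be the averaging idempotent of $U\rtimes GL_1\subset G_{n+1}$. For $j\geqslant0$ the
operator $X^{-j}$ is given by an element of $\eps_1\scrO G_{n+1}\eps_1$ which commutes with
$G_n$. Its component supported on $P$ is $\eps_1\zeta_j$ with $\zeta_j$ central in $\scrO G_n$.
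The trace of $X^{-j}$ on $F(\chi)$ is $[G_{n+1}:P]\,\chi(\zeta_j)$. So $\zeta_j$ acts on
$\chi_{\xi,\mu}$ by the scalar
$$\omega_j=\sum_Aw_A\res(A)^{-j},\qquad
w_A=\frac{\dim\chi_{\xi,\mu\cup A}}{\dim F(\chi_{\xi,\mu})}=\frac{c_\mu}{c_{\mu\cup A}},$$
where $c_\mu$ is the Schur element. Fix $N>|\mu|+1$ and let $Z$ be the list of the numbers
$Q_pv^{\mu^p_i+N-i}$ for $p=1,2$ and $1\leqslant i\leqslant N$. It contains $Q_1$ and $Q_2$. By
Hoefsmit's formula, see \cite{GIM}, $c_\mu$ is equal, up to a factor depending only on $|\mu|$
and $N$, to
$$\prod_{Q_pv^b\in Z}\ \prod_{k=1}^b(Q_pv^k-Q_1)(Q_pv^k-Q_2)$$
divided by the Vandermonde determinant of $Z$. Adding $A$ replaces $z_A=v^{N-1}\res(A)$ by
$vz_A$. Hence the numbers $z_Aw_A$ are proportional to the residues at $u=z_A$ of
$$R(u)=\frac1{(vu-Q_1)(vu-Q_2)}\prod_{z\in Z}\frac{vu-z}{u-z}.$$
This function vanishes at infinity. Its poles are the $z_A$ with $A$ addable, its zeros are the
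$v^{N-1}\res(A)$ with $A$ removable, and all of them are simple. Since $\sum_Aw_A=1$, we get
$\sum_Aw_A/(1-u/z_A)=R(u)/R(0)$. After rescaling $u$, this reads
$$\sum_{j\geqslant0}\omega_ju^j=
\frac{\prod_{A\text{ removable}}(1-u/\res(A))}{\prod_{A\text{ addable}}(1-u/\res(A))}
\quad\text{in }\scrO[[u]].$$
The reduction of the left side depends only on the block. Hence so does, for each $i\in I$, the
number of addable $i$-nodes minus the number of removable $i$-nodes.
\end{proof}

By \cite[prop.~1.9]{DVV2}, the simple modules form a perfect basis of $[\scrU_\kk]$. Its crystal
$B(\scrU_\kk)$ is the weak Harish-Chandra branching graph, the operator $\tilde f_i$ sending $D$
to the head of $F_i(D)$.

\subsection{Induction of the modules $\St_e$}
From here until the end of Section \ref{sec:top} we allow $e=1$. Fix a simple cuspidal unipotent
$\kk G_r$-module $C$, and put $M_m=C\circ P_m$ and $\scrH_m=\End(M_m)$.

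\begin{proposition}\label{prop:wreath}
We have $\scrH_m\simeq\kk[x_1,\dots,x_m]/(x_1^2,\dots,x_m^2)\rtimes\frakS_m$. The subalgebra
$\kk\frakS_m$ is the image of $\End(P_m)$, and for $j\leqslant m'\leqslant m$ the element $x_j$ of
$\scrH_m$ is induced from the element $x_j$ of $\scrH_{m'}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dec}(a), $C$ is a composition factor of the reduction of a unipotent character
$\chi$. The module $\rho$ is cuspidal, and it does not occur in $r_e(\chi)$ because its character
is not unipotent. So the Mackey formula shows that $\chi\circ\rho=\chi_1+\chi_2$ with
$\chi_1\neq\chi_2$ irreducible. We claim that their degrees have ratio $v^{e/2}$.

Let $\chi^\circ$ be a unipotent character of $G_r^\circ$. The semisimple label of
$\chi^\circ\boxtimes\rho$ has odd order. Its eigenvalues other than 1 are the conjugates of
$\theta$, each with multiplicity 2. Its centralizer in the dual of $G^\circ_{r+e}$ is a rational
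Levi subgroup of type $G_r^{\circ*}\times\GU_2(v^{e/2})$. Its centralizer in the dual of
$G_r^\circ\times GL_e$ is the split Levi subgroup $G_r^{\circ*}\times\GL_1(v^e)$ of that group.
In this situation the Jordan decomposition is given, up to sign, by Lusztig induction
\cite[thm.~13.25]{DM}, which is transitive. Thus the character of $G^\circ_{r+e}$ induced from
$\chi^\circ\boxtimes\rho$ has two constituents. They correspond to the trivial and Steinberg
characters of $\GU_2(v^{e/2})$, so their degrees are $d$ and $v^{e/2}d$ for some $d$. The
restriction of $\chi\circ\rho$ to $G_{r+e}^\circ$ is a sum of conjugates of one such induced
character. By Clifford theory, the constituents of the restriction of each $\chi_i$ all have the
same degree. The claim follows.

Let $u_1,u_2\in\scrO^\times$ be the eigenvalues of $B_{s_0}$ on $\chi_1,\chi_2$. Lemma
\ref{lem:B}(c) gives $u_1=-v^{\pm e/2}u_2$, so by \eqref{eq:unitary} they have the same image $u$
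in $\kk$. Hence $(B_{s_0}-u)^2$ vanishes on $Y\circ\St_e$, where $Y$ is the reduction of a lattice
affording $\chi$. By naturality and exactness it vanishes on $C\circ\St_e$.

Since $v^e=1$ in $\kk$, the affine Hecke algebra of Lemma \ref{lem:B} is
$\kk[X_1^{\pm1},\dots,X_m^{\pm1}]\rtimes\frakS_m$. Put $x_j=X_j-u$. We obtain a surjection from the
algebra in the statement onto $\scrH_m$, and both have dimension $2^mm!$. The last two
assertions hold by construction.
\end{proof}

\section{Weakly cuspidal modules}\label{sec:top}

Let us call a unipotent module $D$ \emph{singular} if $e=1$ or $r_1(D)=0$. For $e\geqslant2$ these
are the weakly cuspidal modules. If $D\neq0$, its \emph{depth} is the largest $j$ such that
$r_j(D)\neq0$.

\subsection{A quotient of the induced module}
Keep the notation of Proposition \ref{prop:wreath}. Let $J_m\subset\scrH_m$ be the nilpotent
ideal generated by the $x_j$, and set
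$$N_m=M_m/M_mJ_m.$$
The algebra $\scrH_m/J_m=\kk\frakS_m$ acts on $N_m$. Write $G=G_{r+em}$ and $L=G_r\times GL_{em}$.
Let $\eps$ now be the idempotent of the unipotent radical attached to $L$, so that
$r_{em}(Y)=\eps Y$. The Mackey formula gives
\begin{equation}\label{eq:mackey}
r_j(M_m)=0\ \text{ if }e\nmid j\text{ or }j>em,\qquad
\eps M_m\simeq(C\boxtimes P_m)^{\oplus2^m}.
\end{equation}

\begin{lemma}\label{lem:N}\hfill
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] Every composition factor of $M_m$ is a composition factor of $N_m$.
\item[$\mathrm{(b)}$] We have $\eps N_m\simeq C\boxtimes P_m$ as $(\kk L,\kk\frakS_m)$-bimodules.
\item[$\mathrm{(c)}$] The algebras $\eps\kk G\eps$ and $\kk L$ have the same image in
$\End_\kk(\eps N_m)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $M_mJ_m^i/M_mJ_m^{i+1}$ is a quotient of a sum of copies of $N_m$, which proves (a).

Put $Y=C\boxtimes P_m$, so that $\End_L(Y)=\kk\frakS_m$. By \eqref{eq:mackey} the evaluation map
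$$Y\otimes_{\kk\frakS_m}\Hom_L(Y,\eps M_m)\longrightarrow\eps M_m$$
is an isomorphism of $(\kk L,\scrH_m)$-bimodules. By adjunction, $\Hom_L(Y,\eps M_m)=\scrH_m$ as
a $(\kk\frakS_m,\scrH_m)$-bimodule. Therefore
$\eps N_m\simeq Y\otimes_{\kk\frakS_m}\scrH_m/J_m=Y$, which is (b).

The action of $\eps\kk G\eps$ on $\eps N_m$ commutes with $\frakS_m$. By (b), its image lies in
$\End_\kk(C)\otimes\End_{\kk\frakS_m}(P_m)$. By Burnside's theorem and (G3), this algebra is the
image of $\kk L$. The reverse inclusion holds because $\kk L\eps\subset\eps\kk G\eps$.
\end{proof}

\subsection{The last non-zero restriction}

\begin{theorem}\label{thm:top}\hfill
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] Let $D$ be a simple singular unipotent module of depth $j$. Then
$r_j(D)\simeq C\boxtimes S(\sigma)$ for a simple cuspidal unipotent module $C$ and a partition
$\sigma$ with $j=e|\sigma|$. Moreover $r_i(D)=0$ if $e\nmid i$.
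\item[$\mathrm{(b)}$] Every such pair $(C,\sigma)$ comes from a unique simple singular module
$D(C,\sigma)$. It is both the head and the socle of $C\circ S(\sigma)$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose a simple submodule $C\boxtimes S$ of $r_j(D)$. If $r_i(C)\neq0$ with $i>0$, then
$r_{i+j}(D)\neq0$ by transitivity. So $C$ is cuspidal. If $e\geqslant2$, the restriction of $S$ to
$GL_{j-1}\times GL_1$ vanishes because $r_1(D)=0$. So in all cases $S=S(\sigma)$ with
$\sigma\vdash m$ and $j=em$. By adjunction $D$ is a quotient of $C\circ S(\sigma)$. By (G1) it is
a composition factor of $M_m$, hence of $N_m$.

Recall that if $D'$ is a simple $\kk G$-module with $\eps D'\neq0$, then $\eps D'$ is a simple
$\eps\kk G\eps$-module which determines $D'$. By Lemma \ref{lem:N}(c), if $D'$ is also a
composition factor of $N_m$, then $\eps D'$ is a simple $\kk L$-module, and this $\kk L$-module
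determines $D'$ among the composition factors of $N_m$. Together with \eqref{eq:mackey}, this
proves (a) and the uniqueness in (b).

Conversely, let $(C,\sigma)$ be given with $\sigma\vdash m$. By Lemma \ref{lem:N}(b) and (G1),
$C\boxtimes S(\sigma)$ is a composition factor of $\eps N_m$. So it equals $\eps D$ for a
composition factor $D$ of $N_m$, and $D$ is singular of depth $em$ by \eqref{eq:mackey}. Finally,
for any composition factor $D'$ of $C\circ S(\sigma)$ the module $\eps D'$ is simple or zero. By
adjunction, the spaces $\Hom(C\circ S(\sigma),D')$ and $\Hom(D',C\circ S(\sigma))$ have
dimension 1 if $D'\simeq D$, and vanish otherwise.
\end{proof}

\subsection{The branching rule}
The same lemma describes induction from an arbitrary singular simple module. This result is not
needed in Section \ref{sec:series}.

\begin{theorem}\label{thm:branching}
Let $\sigma\vdash a$, $\tau\vdash b$ and $m=a+b$. Every simple quotient of
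$D(C,\sigma)\circ S(\tau)$ has the form $D(C,\pi)$ with $\pi\vdash m$. For each $\pi\vdash m$,
$$\Hom_{G}\big(D(C,\sigma)\circ S(\tau),D(C,\pi)\big)\simeq
\Hom_{GL_{em}}\big(S(\sigma)\circ S(\tau),S(\pi)\big).$$
\end{theorem}

\begin{proof}
A simple quotient is a composition factor of $M_m$, and by adjunction and transitivity it is not
killed by $r_{em}$. This gives the first claim.

Put $G'=G_{r+ea}\times GL_{eb}$ and $L'=G_r\times GL_{ea}\times GL_{eb}$. Let $\eps'\in\kk G'$ be
the idempotent giving the restriction to $L'$, and $\mathscr A=\eps'\kk G'\eps'$. Consider the
$G'$-modules $Y=D(C,\sigma)\boxtimes S(\tau)$ and $Z=r_{eb}D(C,\pi)$. By adjunction and Theorem
\ref{thm:top}, the two sides of the formula are $\Hom_{G'}(Y,Z)$ and $\Hom_{L'}(\eps'Y,\eps'Z)$.
We identify both with $\Hom_{\mathscr A}(\eps'Y,\eps'Z)$.

Let $D'\boxtimes S'$ be a simple submodule of $Z$. Then $D'$ is singular, say $D'=D(C',\sigma')$,
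and $D(C,\pi)$ is a quotient of $C'\circ S(\sigma')\circ S'$. By adjunction and
\eqref{eq:vanish}, the depth of $D(C,\pi)$ is $e|\sigma'|+eb$. Thus $|\sigma'|=a$, and no non-zero
submodule of $Z$ is killed by $\eps'$. On the other hand, $\eps'$ kills the kernel of the
surjection $\kk G'\eps'\otimes_{\mathscr A}\eps'Y\to Y$. Hence
$\Hom_{G'}(Y,Z)=\Hom_{\mathscr A}(\eps'Y,\eps'Z)$.

By Lemma \ref{lem:N}(b) and the Mackey formula, $\eps'r_{eb}(N_m)$ is a sum of copies of
$C\boxtimes P_a\boxtimes P_b$. The inclusion of each copy extends to a $G'$-linear map
$f:M_a\boxtimes P_b\to r_{eb}(N_m)$, which is adjoint to a map $M_m\to N_m$. Lemma \ref{lem:N}(b)
also shows that $\Hom_G(M_m,N_m)=\scrH_m/J_m$. Since induction maps $J_a$ into $J_m$, the map $f$
factors through $N_a\boxtimes P_b$. So the $\mathscr A$-module $\eps'r_{eb}(N_m)$ is a quotient of
a sum of copies of $\eps'(N_a\boxtimes P_b)$. Therefore $\eps'Y$ and $\eps'Z$ are both
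subquotients of such a sum. By Lemma \ref{lem:N}(c) for $N_a$, every element of $\mathscr A$ acts
on $\eps'Y\oplus\eps'Z$ as some element of $\kk L'$ does. So all $L'$-linear maps
$\eps'Y\to\eps'Z$ are $\mathscr A$-linear.
\end{proof}

\section{The Harish-Chandra series}\label{sec:series}

Except in \S\ref{ssec:e=1}, we assume that $e\geqslant2$. Put $B=\bigsqcup_\xi B(s_\xi)$. For
$\lambda=(\xi,\mu)\in B$ we use the notation and terminology of \S\ref{ssec:cherednik} with
$s=s_\xi$. Thus $[\scrU_\kk]$ has two perfect bases, formed by the simple $\kk G_n$-modules and
by the classes $[L(\lambda)]$. Both are homogeneous for the grading by $n$, whose pieces are
finite dimensional.

\subsection{Cuspidal modules and highest weight vectors}
Let $V=\bigcap_i\ker e_i\subset[\scrU_\kk]$, and let $V_j\subset V$ be the common kernel of the
maps $\delta_i$ with $i>j$. We say that the source $\tilde a_\sigma\lambda^\circ$ has depth
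$e|\sigma|$. For unitary groups, part (b) below is \cite[thm.~5.10]{DVV2}.

\begin{proposition}\label{prop:V}\hfill
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] The simple singular modules of depth $\leqslant j$ form a basis of $V_j$. So
do the classes $[L(\lambda)]$, where $\lambda$ runs over the sources of depth $\leqslant j$.
\item[$\mathrm{(b)}$] The simple cuspidal unipotent modules form a basis of the space of vectors
killed by all the $e_i$ and by all the Heisenberg operators $p_{ek}^\perp$, $k\geqslant1$.
\item[$\mathrm{(c)}$] The modules $D(C,\sigma)$ and $C$ have the same weight for $\frakg$, and so
do the vertices $\tilde a_\sigma\lambda^\circ$ and $\lambda^\circ$.
\end{itemize}
\end{proposition}

\begin{proof}
The elements of a perfect basis which lie in $V$ form a basis of $V$
\cite[prop.~1.10(a)]{DVV2}. In both bases, the images under $\delta_i$ of the elements of depth
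$i$ are linearly independent. This follows from Theorem \ref{thm:top} and \eqref{eq:rdelta} for
the first basis, and from Lemma \ref{lem:topO} for the second. So a combination in which the
largest depth is $i$ is not killed by $\delta_i$. This proves (a).

If $e\nmid k$, then $\delta_k$ vanishes on $V$ by Theorem \ref{thm:top}(a), and so does
$p_k^\perp$. Hence for $x\in V$ only the operators $p_{ek}^\perp$ contribute to \eqref{eq:MN}. So
the space in (b) is $V_0$. A rim hook of length $ek$ has $k$ nodes of each content modulo $e$, so
the operators $p_{ek}^\perp$ preserve weights. Part (c) follows by applying $\delta_{e|\sigma|}$.
\end{proof}

\subsection{The theorem}
By (O5), each vertex of $B$ can be written as
\begin{equation}\label{eq:normal}
\lambda=\tilde f_{i_1}\cdots\tilde f_{i_c}\,\tilde a_\sigma(\lambda^\circ)
\end{equation}
with $\lambda^\circ$ cuspidal, and the triple $(c,\sigma,\lambda^\circ)$ is unique.

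\begin{theorem}\label{thm:main}
Let $\ell$ be an odd unitary prime with $e\geqslant2$. There is a bijection
$\lambda\mapsto D_\lambda$ from $B$ to $\Irr(\scrU_\kk)$, compatible with the grading by $n$, with
the following properties.
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] It is an isomorphism of crystals $B\to B(\scrU_\kk)$.
\item[$\mathrm{(b)}$] The module $D_\lambda$ is cuspidal if and only if $L(\lambda)$ is finite
dimensional.
\item[$\mathrm{(c)}$] If $\lambda^\circ$ is cuspidal, then $D_{\tilde a_\sigma\lambda^\circ}$ is the
head $D(D_{\lambda^\circ},\sigma)$ of $D_{\lambda^\circ}\circ S(\sigma)$.
\item[$\mathrm{(d)}$] Let $\lambda$ be as in \eqref{eq:normal}, and let $D_{\lambda^\circ}$ be a
module of $G_r$. With $m_j=m_j(\sigma)$ as in \eqref{eq:mj}, the cuspidal support of $D_\lambda$ is
$$\Big(G_r\times GL_1^{\,c}\times\prod_{j\geqslant0}GL_{e\ell^j}^{\,m_j}\ ,\ \
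D_{\lambda^\circ}\boxtimes\St_1^{\boxtimes c}\boxtimes\St_e^{\boxtimes m_0}\boxtimes
\St_{e\ell}^{\boxtimes m_1}\boxtimes\cdots\Big).$$
\end{itemize}
If $q$ is odd or $G_n$ is unitary, the labelling $D_\lambda=D_{\chi_\lambda}$ given by the
decomposition matrix has all these properties.
\end{theorem}

\begin{proof}
Property (d) follows from the other three. Indeed, they show that $D_\lambda$ is a quotient of
$F^c(D_{\lambda^\circ}\circ S(\sigma))$ with $D_{\lambda^\circ}$ cuspidal. By (G1), the module
$S(\sigma)$ is a quotient of the module induced from $\boxtimes_j\St_{e\ell^j}^{\boxtimes m_j}$.

\smallskip

\emph{First assume that $q$ is odd or that $G_n$ is unitary}, and put $D_\lambda=D_{\chi_\lambda}$.
Write $\nu<\lambda$ if $\chi_\nu$ and $\chi_\lambda$ are characters of the same group and
$a(\chi_\nu)<a(\chi_\lambda)$. Lemmas \ref{lem:order} and \ref{lem:dec}(b), with \eqref{eq:a}, give
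\begin{equation}\label{eq:tri}
[L(\lambda)]=[D_\lambda]+\sum_{\nu<\lambda}t_{\lambda\nu}\,[D_\nu]
\end{equation}
for some integers $t_{\lambda\nu}$. A unitriangular bijection between two perfect bases is a
crystal isomorphism \cite[prop.~1.10(b)]{DVV2}. This proves (a), exactly as in \emph{loc.\ cit.}

If $[L(\lambda)]\in V_j$, then $[D_\lambda]\in V_j$ by \eqref{eq:tri} and Proposition
\ref{prop:V}(a). The converse follows by counting dimensions for each $n$. So $\lambda$ is a
source of depth $j$ if and only if $D_\lambda$ is singular of depth $j$. The case $j=0$ is (b).

Fix $n$ and $j$, and let $\Sigma$ be the finite set of sources of depth $j$ which label modules of
$G_n$. For $\lambda\in\Sigma$ we define two pairs
$$\alpha(\lambda)=(\lambda^\circ,\sigma)\ \text{ if }\lambda=\tilde a_\sigma\lambda^\circ,\qquad
\beta(\lambda)=(\nu^\circ,\tau)\ \text{ if }D_\lambda=D(D_{\nu^\circ},\tau).$$
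The maps $\alpha$ and $\beta$ are injective, and (c) says that they are equal. Let
$\alpha(\lambda)=(\lambda^\circ,\sigma)$. Both $[L(\sigma^{[e]})]$ and $[S(\sigma)]$ belong to bases
of $\Lambda_j$ which are unitriangular with respect to the Schur functions for the dominance
order. Together with \eqref{eq:tri}, this shows that $[D_{\lambda^\circ}]\otimes[S(\sigma)]$ has
coefficient 1 in the expansion of $[L(\lambda^\circ)]\otimes[L(\sigma^{[e]})]$ in terms of simple
modules. Now apply $\delta_j$ to \eqref{eq:tri}, in which only singular modules of depth
$\leqslant j$ occur. By Lemma \ref{lem:topO} and Theorem \ref{thm:top}, there is an element
$\varphi(\lambda)\in\Sigma$ such that
$$\beta(\varphi(\lambda))=\alpha(\lambda),\qquad\varphi(\lambda)=\lambda\ \text{ or }\ \varphi(\lambda)<\lambda.$$
Since $\alpha$ is injective, $\varphi$ is a permutation of $\Sigma$. It preserves the sum of the
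$a$-values, so it is the identity. This proves (c).

\smallskip

\emph{Now let $q$ be arbitrary.} By Proposition \ref{prop:V}(a), the simple cuspidal modules and
the classes $[L(\lambda^\circ)]$ with $\lambda^\circ$ cuspidal are two bases of $V_0$. Both consist
of homogeneous weight vectors. So we can choose a bijection
$\lambda^\circ\mapsto D_{\lambda^\circ}$ between them which preserves $n$ and the weight. We extend
it to all sources by the rule (c). By (O5), Theorem \ref{thm:top} and Proposition
\ref{prop:V}(c), we get a bijection between the sources of $B$ and those of $B(\scrU_\kk)$ which
preserves $n$ and the weight. By \cite[thm.~5.37]{BK}, the crystal of a perfect basis is the
disjoint union, over its sources, of the crystals of the simple integrable modules with the
corresponding highest weights. So our bijection extends uniquely to a crystal isomorphism, and
this isomorphism satisfies (a), (b) and (c).
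\end{proof}

\begin{remark}
The hypothesis on $q$ in the last sentence of the theorem is used only through Lemma
\ref{lem:dec}(b). So that sentence holds for even $q$ whenever the conclusion of this lemma does.
In any case, the number of simple cuspidal unipotent modules of $G_n$ depends only on the tower,
on $n$ and on $e$.
\end{remark}

\begin{remark}
Let $G_n\neq\Or_2^+(q)$ be an even orthogonal group. Harish-Chandra restriction commutes with
restriction to $G_n^\circ$. So a simple module is cuspidal if and only if the constituents of its
restriction are, and the theorem gives the cuspidal supports of the simple unipotent
$\kk G_n^\circ$-modules up to conjugation by $G_n$.
\end{remark}

\begin{example}\label{ex}
Take $G_n=\Sp_{2n}(q)$ with $q$ odd and $\ell\mid q+1$, so that $e=2$. Let $\xi$ be the trivial
character of $G_0$. Then $s_\xi=(0,0)$, and the periods of the empty abacus lie alternately on the
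first and second rows. Thus $\tilde a_{(1^3)}(\emptyset)=((1^4),(1^2))$. The corresponding simple
module of $\Sp_{12}(q)$ has cuspidal support $(\GL_2(q)^3,\St_2^{\boxtimes3})$ if $\ell>3$, and
$(\GL_6(q),\St_6)$ if $\ell=3$.
\end{example}

\subsection{Unitary groups with $\ell\mid q+1$}\label{ssec:e=1}
This is the case $e=1$. At least for large $\ell$ it goes back to Geck, Hiss and Malle, see
\cite{GHM}. We label the unipotent characters $\chi_\lambda$ and the simple modules $D_\lambda$ of
$\GU_N(q)$ by the partitions of $N$, so that the decomposition matrix is unitriangular for the
dominance order \cite{Ge91}. Each partition can be written uniquely as a row-wise sum
$\lambda=\lambda^\circ+2\sigma$ with $\lambda^\circ_i-\lambda^\circ_{i+1}\leqslant1$ for all $i$.

\begin{proposition}\label{prop:e=1}
For every odd prime $\ell$ dividing $q+1$, the module $D_{\lambda^\circ}$ is cuspidal and
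$D_\lambda=D(D_{\lambda^\circ},\sigma)$. The cuspidal support of $D_\lambda$ is therefore
$D_{\lambda^\circ}\boxtimes\big(\boxtimes_{j\geqslant0}\St_{\ell^j}^{\boxtimes m_j(\sigma)}\big)$.
\end{proposition}

\begin{proof}
Up to signs, the multiplicities in the character induced from $\chi_\nu\boxtimes s_\tau$ are the
Schur coefficients of $s_\nu\cdot s_\tau[p_2]$, see \cite[lem.~5.7(c)]{DVV2}. This product is
$s_{\nu+2\tau}$ plus terms which are lower for the dominance order. Harish-Chandra induction
preserves Lusztig series. So the projective cover of $D_{\lambda^\circ}\boxtimes S_\sigma$ induces
to a projective module whose character has unipotent part $\chi_\lambda$ plus lower terms. This
module has the projective cover of $D_\lambda$ as a summand. By adjunction,
$D_{\lambda^\circ}\boxtimes S_\sigma$ is a composition factor of $r_{|\sigma|}(D_\lambda)$, so
$D_\lambda$ has depth at least $|\sigma|$.

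We now argue by induction on $N$. Let $j\geqslant1$. By Theorem \ref{thm:top} and the induction
hypothesis, the number of simple modules of depth $\geqslant j$ is the number of
$\lambda\vdash N$ with $|\sigma|\geqslant j$. So $D_\lambda$ has depth exactly $|\sigma|$, and
Theorem \ref{thm:top} and (G1) complete the proof.
\end{proof}

\end{document}
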